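\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\BB{{\mathcal B}}
\newcommand\DD{{\mathcal D}}
\newcommand\LL{{\mathcal L}}
\newcommand\MM{{\mathcal M}}
\newcommand\PP{{\mathcal P}}
\newcommand\TT{{\mathcal T}}
\newcommand\eps{\varepsilon}
\newcommand\vv{\langle v\rangle}
\newcommand\step[1]{\smallskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Exact relaxation for the Landau equation]{The Landau equation with Coulomb potential:\\ the exact law of relaxation to equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

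\begin{abstract}
We find the leading term in the convergence to equilibrium for the nonlinear Landau--Coulomb equation on a torus, with or without the self-consistent electric field. If the initial tail is lighter than that of the limiting Maxwellian, the relative entropy is equivalent to
$\frac{\sqrt{10}}{2\pi}\exp(-(9t^2/5)^{1/3})$, whatever the initial datum. We also identify the leading term of the solution itself, and we prove that the Maxwellian tail forms behind an error function front at $|v|=(6t)^{1/3}$. The results are unconditional for spatially homogeneous data of any size. In the inhomogeneous case they hold for every solution which stays bounded in a polynomially weighted $L^\infty$ space and away from vacuum. In particular the exponent $2/3$ of Strain and Guo is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the large time behaviour of the Vlasov--Poisson--Landau system
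\begin{equation}\label{VPL}
\partial_tf+v\cdot\nabla_xf-\nabla_x\phi\cdot\nabla_vf=Q(f,f),\qquad -\Delta_x\phi=q(\rho-1),\qquad \rho:=\int f\,dv,
\end{equation}
with initial datum $f_0\ge0$. Here $v\in\R^3$, and $x$ belongs to a flat three-dimensional torus $\T$ whose measure $dx$ is normalized to one. The potential $\phi$ has mean zero and $q\ge0$ is a constant, so that $q=0$ gives the Landau equation. The collision operator is that of the Coulomb interaction:
\begin{gather*}
Q(g,f):=\nabla_v\cdot\big(A[g]\nabla_vf-b[g]f\big)=A[g]:\nabla_v^2f+8\pi gf,\\
A[g]:=a*_vg,\qquad b[g]:=-\frac{2v}{|v|^3}*_vg,\qquad a(v):=\frac1{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big).
\end{gather*}
We normalize the conserved quantities by
\begin{equation}\label{cons}
\iint f\,dxdv=1,\qquad \iint vf\,dxdv=0,\qquad \iint(|v|^2+\phi)f\,dxdv=3,
\end{equation}
so that the equilibrium is $\mu(v):=(2\pi)^{-3/2}e^{-|v|^2/2}$. Other values of these quantities, and other collision frequencies, reduce to this case by a Galilean transformation and a scaling, which only modify $q$ and $\T$.

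A \emph{solution} is a nonnegative function, continuous for $t\ge0$, of class $C^1$ in $(t,x)$ and $C^2$ in $v$ for $t>0$, which satisfies \eqref{VPL}, \eqref{cons} and the $H$-theorem
\begin{equation}\label{Hthm}
\iint f(t)\log f(t)+\int_0^t\!\!\int\DD(f)\,dxds\le\iint f_0\log f_0 .
\end{equation}
With the notation $f_*=f(v_*)$, the entropy production is
$$\DD(f):=2\iint|v-v_*|^{-3}\big|(v-v_*)\times(\nabla_v-\nabla_{v_*})\sqrt{ff_*}\big|^2dvdv_* .$$
We write $\vv:=(1+|v|^2)^{1/2}$ and
$$\|g\|_\ell:=\sup_{x,v}\vv^\ell|g|,\qquad H(f|\mu):=\iint f\log\frac f\mu,\qquad \erfc(y):=\frac2{\sqrt\pi}\int_y^\infty e^{-s^2}ds.$$

Fast particles feel little friction, and the linearized collision operator has no spectral gap. The linear model for this situation is the Fokker--Planck equation with a confinement potential of order $|x|^\gamma$, $0<\gamma<1$. It was studied by Toscani and Villani \cite{TV} together with the Landau equation, and then by Kavian, Mischler and Ndao \cite{KMN}, who proved upper bounds of order $\exp(-\lambda t^{\gamma/(2-\gamma)})$. The Coulomb interaction corresponds to $\gamma=4/5$, hence to $\exp(-\lambda t^{2/3})$. We address the question behind these works: how fast does the nonlinear equation actually relax? We consider two situations.

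\smallskip\noindent{\bf Case 1.} The datum $f_0=f_0(v)$ is continuous, $f_0/\mu$ is bounded, and $f$ is the global spatially homogeneous solution of Guillen and Silvestre \cite{GS}. Nothing is assumed about $f$, and $f_0$ may be far from $\mu$.

\smallskip\noindent{\bf Case 2.} In the general case, $f$ is any solution such that
\begin{equation}\label{hyp}
\sup_{t\ge0}\|f(t)\|_{10}<\infty,\qquad \liminf_{t\to\infty}\ \inf_{x\in\T}\rho(t,x)>0.
\end{equation}
These bounds hold for the smooth solutions near $\mu$ built in \cite{Guo02} for $q=0$ and in \cite{CLN} for $q>0$; see also \cite{Guo12}. For large inhomogeneous data they are an assumption.

\smallskip
We set
\begin{equation}\label{Theta}
\Lambda:=\Big(\frac9{20}\Big)^{1/3},\qquad \Theta(t):=\frac{\sqrt{10}}{6\pi}\,\Gamma\Big(\frac53\Big)\,(1620\,t)^{2/9}\,e^{-\Lambda t^{2/3}} .
\end{equation}

\begin{theo}\label{main}
Let $f$ be as in {\bf Case 1} or {\bf Case 2}.

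{\rm(i)} If $f_0/\mu$ is bounded, there is a constant $C$ such that $f\le C\mu$ for all $t\ge0$ and
$$\|f(t)-\mu\|_{9/2}\le C\,\Theta(t),\qquad H(f(t)|\mu)\le C\exp\big(-(9t^2/5)^{1/3}\big),\qquad\forall\,t\ge1.$$

{\rm(ii)} If $f_0/\mu\to0$ as $|v|\to\infty$, uniformly in $x$ (for instance if $f_0$ has compact support), then, as $t\to\infty$,
\begin{gather}
H(f(t)|\mu)\sim\frac{\sqrt{10}}{2\pi}\exp\big(-(9t^2/5)^{1/3}\big),\label{lawH}\\
\Big\|\frac{f(t)-\mu}{\Theta(t)}-(|v|^2-3)\mu\Big\|_{9/2}\to0,\label{lawf}\\
\sup_{x,v}\Big|\frac{f(t,x,v)}{\mu(v)}-\frac12\erfc\big(|v|-(6t)^{1/3}\big)\Big|\to0.\label{front}
\end{gather}
\end{theo}

\begin{rem}
The laws \eqref{lawH}--\eqref{front} depend neither on $f_0$, nor on $q$, nor on $\T$. Since $\|\cdot\|_{9/2}$ controls every Lebesgue norm, \eqref{lawf} gives an equivalent of $\|f(t)-\mu\|_{L^p}$ for $1\le p\le\infty$. It says that the bulk of the plasma is a Maxwellian of temperature $1+2\Theta(t)$: the bulk holds the energy which is still missing from the tail. The assumption in (ii) cannot be weakened to that of (i), see Remark~\ref{remlimit}. Our proof uses compactness, and does not quantify the time after which the asymptotic regime sets in.
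\end{rem}

\begin{rem}
For large homogeneous data, algebraic rates were obtained in \cite{TV} for mollified soft potentials. For the Coulomb potential, Carrapatoso, Desvillettes and He \cite{CDH} proved algebraic and stretched exponential bounds for weak solutions. Carrapatoso and Mischler \cite[Corollary 1.3]{CM} improved these to $\exp(-\lambda t^{s/3})$, $s<1/2$. Close to equilibrium, the bound $\exp(-\lambda t^{2/3})$, with an unspecified $\lambda>0$, is due to Strain and Guo \cite{SG}. It was extended to larger spaces in \cite{CM}, and proved for $q>0$ in \cite{CLN}. All these results are upper bounds. They allow tails heavier than $\mu$, for which we give no asymptotics. We know of no earlier lower bound of the same order, even for small homogeneous data.
\end{rem}

\begin{rem}
For large inhomogeneous solutions and $q=0$, Desvillettes and Villani \cite{DV} proved convergence faster than any power of $t$, assuming uniform bounds on all derivatives and moments, and a pointwise lower bound. The bound $\exp(-\lambda t^{2/3})$ is obtained in \cite[Corollary 1.4]{CM} from uniform bounds on a high Sobolev norm and on a Gaussian moment, and from a lower bound on $\rho$. Assumption \eqref{hyp} involves no derivative and no Gaussian moment, and the electric field is allowed.
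\end{rem}

\begin{rem}
The study of the filling of the Maxwellian tail goes back to MacDonald, Rosenbluth and Chuck \cite{MRC}. Bobylev, Gamba and Potapenko \cite{BGP} discuss a formal self-similar description of it, supported by numerical experiments, and the associated stretched exponential relaxation. The picture of a travelling front is thus not ours, but \eqref{front} appears to be its first proof. The front alone does not predict the rate. The mass of $\mu$ beyond it is $\exp(-(10^{1/3}+o(1))\Lambda t^{2/3})$, which is much smaller than $\Theta(t)$.
\end{rem}

\begin{rem}
For a linear, weakly confined Brownian particle, sharp stretched exponential asymptotics were derived at the physical level by Defaveri, Barkai and Kessler \cite{DBK}. The underlying tunnelling effect at the bottom of the spectrum is classical for Schr\"odinger operators, see Yafaev \cite{Yaf}. Our one-dimensional computation uses the standard turning point method \cite{Olver}. The main contribution of this paper is the reduction of the nonlinear system to that computation, with relative error $o(1)$.
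\end{rem}

The proof is organized around the energy $z:=|v|^2/2+\phi$ of a particle. The function $u:=1-e^\phi f/\mu$ solves a diffusion equation with a bounded source. On functions of $z$, and for large $z$, the diffusion operator is close to
$$\BB:=\sqrt{2/z}\,(\partial_z^2-\partial_z).$$
We compare $u$ with $P(t):=e^{t\BB}1$, where $\BB$ carries an absorbing condition at $z=0$. Since $P$ is monotone in both variables, small shifts of $t$ and $z$ turn it into sub- and supersolutions for the operator with the true, nonlinear coefficients. These shifts cost only a factor close to one, even where $P$ is extremely small.

The source is not a perturbation. A Duhamel type inequality shows that its contribution is essentially confined to bounded velocities. After division by its size, this contribution converges to a solution of the linearized system defined for all negative times. Such a solution is a collision invariant, and the conservation laws determine it from the energy of $\mu P$. This gives the upper and lower bounds together.

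Several ingredients come from earlier work. The separation of large and bounded velocities follows the splitting of \cite{KMN,CM}. The factor $e^\phi$ is Guo's \cite{Guo12}. Barriers for the Landau equation appear in \cite{Sil,CSS}, and compactness arguments for the trend to equilibrium in \cite{DD,Lions,Guo02}. The convolution estimate of Lemma~\ref{norms} is the usual one for subexponential functions \cite{CNW}.

Section~\ref{secmodel} treats the operator $\BB$. Section~\ref{seccomp} contains the comparison and compactness tools, which we use in Section~\ref{secbound} to bound $f/\mu$. In the general case, \eqref{front} is proved in Section~\ref{secfront} and the rest of Theorem~\ref{main} in Section~\ref{secdecay}. Section~\ref{sechom} shows that {\bf Case 1} is contained in {\bf Case 2}.

\section{The operator $\BB$ and sharp estimates on its semigroup}\label{secmodel}

Let $\omega(z):=\sqrt{z/2}$ and let $B_s$ be a standard Brownian motion. For $z>0$ we define
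$$X_s:=z+\sqrt2B_s-s,\qquad \sigma_z:=\inf\{s;\ X_s=0\},\qquad \tau_z:=\int_0^{\sigma_z}\omega(X_s)\,ds,$$
and $P(t,z):=\mathbb P(\tau_z>t)$. By a time change, $\tau_z$ is the lifetime of the diffusion with generator $\BB=\omega^{-1}(\partial_z^2-\partial_z)$, killed at $0$. With the Dirichlet condition at $0$, the operator $\BB$ is self-adjoint and nonpositive in $L^2(\mathfrak m)$, where
$$\mathfrak m(dz):=\sqrt{8/\pi}\;\omega(z)e^{-z}dz$$
is the law of $|v|^2/2$ under $\mu$. Thus $P(t)=e^{t\BB}1$. This function is smooth for $t,z>0$, and
\begin{equation}\label{eqP}
\omega\,\partial_tP=\partial_z^2P-\partial_zP .
\end{equation}
In this section only, $z=|v|^2/2$. We put
$$p_t(v):=P(t,|v|^2/2),\qquad M(t):=\int p_t\,\mu\,dv,\qquad E(t):=\int|v|^2p_t\,\mu\,dv .$$
The functions $M$ and $E$ are positive, continuous and nonincreasing. By self-adjointness,
\begin{equation}\label{semigroup}
\int p_t\,p_s\,\mu\,dv=M(t+s).
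\end{equation}

\subsection{Monotonicity and the front}

\begin{lem}\label{basic}
{\rm(a)} We have $\partial_tP\le0\le\partial_zP$, and $P(t,z)/(e^z-1)$ is nonincreasing in $z$. In particular $P(t,z')\le e^{2(z'-z)}P(t,z)$ for $1\le z\le z'$.

{\rm(b)} We have $\int_0^\infty p_t(v)\,dt=\mathbb E\tau_z\le C\vv^3$. As $|v|\to\infty$, $\mathbb E\tau_z\sim|v|^3/6$ and $6\tau_z/|v|^3\to1$ in probability.

{\rm(c)} As $t\to\infty$, $\ \sup_v\big|1-p_t(v)-\frac12\erfc(|v|-(6t)^{1/3})\big|\to0$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{basic}]
For a fixed Brownian path, $\tau_z$ increases with $z$. This and the definition of $P$ give the signs of the derivatives. By \eqref{eqP}, $\partial_z(e^{-z}\partial_zP)\le0$. So $P(t,\cdot)$ is a nonnegative concave function of $e^z-1$, and (a) follows.

Define $\bar\tau$ by $\bar\tau(0)=0$ and $\bar\tau'(z)=\int_0^\infty e^{-y}\omega(z+y)\,dy$. Then $\bar\tau''-\bar\tau'=-\omega$. For large $z$ we have $\bar\tau'=\omega+O(z^{-1/2})$ and $\bar\tau(z)=|v|^3/6+O(|v|)$. It\^o's formula gives
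$$\tau_z-\bar\tau(z)=\sqrt2\int_0^{\sigma_z}\bar\tau'(X_s)\,dB_s .$$
Since $\sigma_z$ and $\sup X$ have moments of all orders, $\mathbb E\tau_z=\bar\tau(z)$. Almost surely, as $z\to\infty$, we have $\sup_{s\le2z}|B_s|=o(z)$ and $\sigma_z\sim z$. The quadratic variation of the right-hand side is therefore equivalent to $\int_0^z(z-s)\,ds=z^2/2$. By the martingale central limit theorem, $\sqrt2(\tau_z-|v|^3/6)/z$ converges in law to a standard Gaussian. This proves (b).

If $|v|=(6t)^{1/3}+y$ with $y$ fixed, then $(t-|v|^3/6)/z\to-y$, so $p_t(v)\to1-\frac12\erfc(y)$. Both sides are monotone in $y$ with values in $[0,1]$, and the limit is a continuous distribution function. Hence the convergence is uniform.
\end{proof}

\subsection{Exact decay estimates}

\begin{lem}\label{mass}
As $t\to\infty$, $\ M(t)\sim\frac{\sqrt{10}}\pi\,e^{-\Lambda t^{2/3}}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{mass}]
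We have $M(t)=\int e^{-\lambda t}d\nu(\lambda)$, where $\nu$ is the spectral measure of $-\BB$ associated with the function $1$. It has no atom at $0$, because $\tau_z$ is finite.

\step1 We compute $\nu$. The function $Y=e^{z/2}\psi$ solves $-\BB Y=\zeta Y$ if and only if
\begin{equation}\label{schr}
\psi''+k^2\psi=0,\qquad k^2:=\zeta\omega(z)-1/4 .
\end{equation}
Let $\zeta$ vary in a compact subset of $\{\operatorname{Re}\zeta>0,\ \operatorname{Im}\zeta\ge0\}$. For $z\ge z_1$ large, the principal root $k$ satisfies $\operatorname{Im}k\ge0$, and $k^{-1/2}(k^{-1/2})''=O(z^{-9/4})$ is integrable. The Liouville--Green theorem \cite[Chapter 6]{Olver} then provides a solution such that
$$\psi_\zeta\sim k^{-1/2}\exp\Big(i\int_{z_1}^zk\Big),\qquad \psi_\zeta'\sim ik\,\psi_\zeta\qquad(z\to\infty).$$
It is given by a uniformly convergent Volterra series, so $\psi_\zeta(0)$ and $\psi'_\zeta(0)$ are continuous in $\zeta$.

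For $\operatorname{Im}\zeta>0$, $\psi_\zeta$ spans the solutions in $L^2(\omega\,dz)$. Hence $(-\BB-\zeta)^{-1}1=(Y-1)/\zeta$ with $Y:=e^{z/2}\psi_\zeta/\psi_\zeta(0)$. Integrating $\zeta\omega e^{-z}Y=-(e^{-z}Y')'$, we get
$$\int\frac{d\nu(\lambda)}{\lambda-\zeta}=\sqrt{\frac8\pi}\,\frac1{\zeta^2}\Big(\frac12+\frac{\psi_\zeta'(0)}{\psi_\zeta(0)}\Big)-\frac1\zeta .$$
For $\zeta=\lambda>0$, the Wronskian $\operatorname{Im}(\psi_\lambda'\overline{\psi_\lambda})$ is identically $1$, and in particular $\psi_\lambda(0)\ne0$. Stieltjes inversion yields
\begin{equation}\label{nu}
d\nu(\lambda)=\sqrt{\frac8\pi}\ \frac{d\lambda}{\pi\lambda^2|\psi_\lambda(0)|^2}.
\end{equation}

\step2 We show that
\begin{equation}\label{gamow}
|\psi_\lambda(0)|^2\sim2\,e^{1/(15\lambda^2)}\qquad(\lambda\to0).
\end{equation}
With $N:=1/(16\lambda^2)$ and $z=2Ny$, equation \eqref{schr} reads $\psi_{yy}=N^2(1-\sqrt y)\psi$. The Langer variable
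$$\xi(y):=(1-\sqrt y)\big(\tfrac45+\tfrac65\sqrt y\big)^{2/3}$$
satisfies $\xi'=-(\frac45+\frac65\sqrt y)^{-1/3}$ and $\xi\xi'^2=1-\sqrt y=-4k^2$. As a function of $s:=N^{2/3}\xi$, the unknown $W:=|\xi'|^{1/2}\psi$ solves
$$W_{ss}=(s+N^{-4/3}\Psi)W,\qquad \Psi:=|\xi'|^{-1/2}\frac{d^2}{d\xi^2}|\xi'|^{1/2}.$$
The function $\Psi$ is smooth for $y>0$. It is $O(\xi^{-2})$ as $y\to\infty$ and $O(y^{-3/2})$ as $y\to0$.

Let $w:=\Bi+i\Ai$, where $\Ai$ and $\Bi$ are the Airy functions. It does not vanish on $\R$, and
$$\sqrt\pi\,|s|^{1/4}w(s)\sim\begin{cases}\exp\big(i(\frac23|s|^{3/2}+\frac\pi4)\big),&s\to-\infty,\\ \exp(\frac23s^{3/2}),&s\to+\infty.\end{cases}$$
Moreover $|\Ai(s)|\le C|w(s)|\exp(-\frac43s_+^{3/2})$. So the kernel $K(s,s'):=\pi(\Bi(s)\Ai(s')-\Ai(s)\Bi(s'))$ obeys $|K(s,s')w(s')|\le C|s'|^{-1/2}|w(s)|$ for $s'\le s$. Iteration of the equation $W(s)=w(s)+N^{-4/3}\int_{-\infty}^sK(s,s')(\Psi W)(s')\,ds'$ produces a solution with
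$$\Big|\frac Ww-1\Big|\le\exp\Big(\frac CN\int_{-\infty}^{\xi}|\Psi|\,|\tilde\xi|^{-1/2}d\tilde\xi\Big)-1 .$$
The right-hand side tends to $0$ as $z\to\infty$, and it is $O(N^{-1/2})$ for $z\ge1$.

The first property shows that $\psi_\lambda$ is a constant multiple of $|\xi'|^{-1/2}W$. It also fixes the modulus of the constant, since $|\xi'|^{-1/2}|s|^{-1/4}=N^{-1/6}|2k|^{-1/2}$. The second property then gives, uniformly for $z\in[1,2]$ and for some $c_\lambda$ of modulus one,
$$\psi_\lambda(z)\sim c_\lambda|k|^{-1/2}e^{\frac23N\xi^{3/2}}\sim c_\lambda\sqrt2\,e^{8N/15-z/2}\qquad(\lambda\to0).$$
We used $\frac23\xi^{3/2}=\frac8{15}-y+O(y^{3/2})$. On $[0,2]$, equation \eqref{schr} converges uniformly to $\psi''=\psi/4$, whose solutions are determined by their values at $1$ and $2$. The last equivalent therefore holds at $z=0$ too, which is \eqref{gamow}.

\step3 Let $\lambda_t:=(2/(15t))^{1/3}$, so that $\frac32\lambda_tt=\Lambda t^{2/3}$. For $\lambda=\lambda_ty$ we have $\lambda t+1/(15\lambda^2)=\lambda_tt\,(y+y^{-2}/2)$. The last factor is minimal at $y=1$, with value $3/2$ and second derivative $3$. For any $\lambda_0>0$, the range $\lambda\ge\lambda_0$ contributes at most $e^{-\lambda_0t}$ to $M(t)$. By \eqref{nu}, \eqref{gamow} and Laplace's method,
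\[
M(t)\sim\sqrt{\frac8\pi}\ \frac1{2\pi\lambda_t}\sqrt{\frac{2\pi}{3\lambda_tt}}\ e^{-\Lambda t^{2/3}}=\frac{\sqrt{10}}\pi\,e^{-\Lambda t^{2/3}}.\qedhere
\]
\end{proof}

For a function $w$ of $v$, or of $(x,v)$, we introduce the norms
$$\|w\|_{(1)}:=\iint\vv^2|w|\mu,\qquad\|w\|_{(2)}^2:=\iint w^2\mu,\qquad\|w\|_{(\infty)}:=\|\mu w\|_{9/2}.$$
By \eqref{semigroup}, $F(t):=\|p_t\|_{(2)}=M(2t)^{1/2}$. For large $t$ we also set
$$j_t:=\int_{t^{1/4}-1}^{t-t^{1/4}}E(s)\,p_{t-s}\,ds .$$

\begin{lem}\label{norms}
The following relations hold as $t\to\infty$.

{\rm(a)} $\|p_t\|_{(1)}\sim E(t)\sim6\Theta(t)$, $\ \|p_t\|_{(\infty)}=o(E(t))$, and $E(t)=o(F(t))$.

{\rm(b)} $E(t-t^{1/4})\sim E(t)$ and $F(t-t^{1/4})\sim F(t)$.

{\rm(c)} $\|j_t\|_{(1)}+\|j_t\|_{(\infty)}=o(E(t))$ and $\|j_t\|_{(2)}=o(F(t))$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{norms}]
\step1 By \eqref{semigroup},
$$\int\mathbb E(\tau_z^{2/3})\,p_t\,\mu\,dv=\frac23\int_0^\infty s^{-1/3}M(t+s)\,ds .$$
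Note that $\lambda_t$ is the derivative of $\Lambda t^{2/3}$. By Lemma~\ref{mass}, the ratio $M(t+y/\lambda_t)/M(t)$ tends to $e^{-y}$, and it is at most $C\exp(-c\min(y,y^{2/3}))$ for $t\ge1$. Hence the above quantity is equivalent to $\Gamma(5/3)\lambda_t^{-2/3}M(t)$.

Lemma~\ref{basic}(b), with Jensen's inequality and Fatou's lemma, gives
$\big|6^{2/3}\mathbb E(\tau_z^{2/3})-|v|^2\big|\le\eps|v|^2+C_\eps$ for every $\eps>0$. Since $\lambda_t\to0$, we deduce
$$E(t)\sim\Gamma(5/3)(6/\lambda_t)^{2/3}M(t)=\Gamma(5/3)(1620\,t)^{2/9}M(t)\sim6\Theta(t).$$
In particular $M=o(E)$, so $\|p_t\|_{(1)}=M+E\sim E$. As $F(t)$ is equivalent to a multiple of $\exp(-2^{-1/3}\Lambda t^{2/3})$, we also get $E=o(F)$ and (b).

\step2 By Lemma~\ref{basic}(a), $(\mu p_t)(v)\le2(\mu p_t)(v_*)$ if $|v|\ge4$ and $|v|/2\le|v_*|\le|v|$. Also $p_t(v)\le p_t(v_*)$ if $|v|\le4\le|v_*|$. Averaging in $v_*$ and using H\"older's inequality, we find
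$$\|p_t\|_{(\infty)}\le C\int\vv^{3/2}p_t\,\mu\,dv\le CM^{1/4}(M+E)^{3/4}=o(E).$$

\step3 For $0\le s\le t/2$ we have $t^{2/3}-(t-s)^{2/3}\le\frac23s^{2/3}$. Therefore
$$E(s)E(t-s)\le CE(t)\,e^{-cs^{2/3}},\qquad F(s)F(t-s)\le CF(t)\,e^{-cs^{2/3}}.$$
Both products are symmetric under $s\mapsto t-s$, and $E\le CF$. Integrating over $t^{1/4}-1\le s\le t-t^{1/4}$ and using (a), we obtain (c).
\end{proof}

\section{Comparison and compactness}\label{seccomp}

Until the end of Section~\ref{secdecay}, $f$ is a solution satisfying \eqref{hyp}, and constants may depend on $f$. We set
$$g:=f-\mu,\qquad\eta(t):=\|g(t)\|_{9/2},\qquad z:=|v|^2/2+\phi(t,x).$$

\subsection{The equation in the energy variable}
Since $a(v-v_*)v=a(v-v_*)v_*$, any function $G$ satisfies
\begin{equation}\label{Abound}
\begin{split}
|A[G]|+|A[G]v|+|A[G]v\cdot v|&\le C\int\frac{\langle v_*\rangle^2|G_*|}{|v-v_*|}\,dv_*\\
&\le C\min\big(\|G\|_{9/2},\ \vv^{-1}\|G\|_6\big),
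\end{split}
\end{equation}
and $|b[G]|\le C\|G\|_{9/2}$. We define
$$c[G]:=\mu^{-1}Q(G,\mu)=A[G]v\cdot v-\tr A[G]+8\pi G .$$
An integration by parts gives $A[\mu]v=-b[\mu]$. By Newton's theorem and $Q(\mu,\mu)=0$,
\begin{equation}\label{Amu}
A[\mu]v=\frac{2v}{|v|^3}\int_{|v_*|\le|v|}\mu_*\,dv_*,\qquad c[\mu]=0 .
\end{equation}
The continuity equation gives $\partial_t\phi=q\Delta^{-1}\nabla_x\cdot\int vg\,dv$. The Green function of $\T$ and its gradient are integrable, so $\phi$ is $C^1$. With $S:=c[g]+\partial_t\phi$, we have
\begin{equation}\label{Sbound}
|\phi|+|\nabla_x\phi|+|\partial_t\phi|+|S|\le C\eta .
\end{equation}
Since $\iint\phi f=\int\phi(\rho-1)\,dx$, the conservation laws imply
\begin{equation}\label{consg}
\iint g=0,\qquad\iint vg=0,\qquad\iint|v|^2g=O(\eta^2).
\end{equation}

Let $\TT:=\partial_t+v\cdot\nabla_x-\nabla_x\phi\cdot\nabla_v$. We use the two linear operators
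$$\MM w:=\TT w-Q(f,w),\qquad\PP w:=\TT w-A[f]:\nabla_v^2w+2A[f]v\cdot\nabla_vw .$$
We have $\MM f=0$. Since $\TT z=\partial_t\phi$ and $c[f]=c[g]$,
\begin{equation}\label{conj}
\MM(e^{-z}w)=e^{-z}(\PP w-Sw).
\end{equation}
Introduce the bounded functions $\alpha:=A[f]v\cdot v$ and $\beta:=\partial_t\phi+\alpha-\tr A[f]$. If $U=U(t,z)$, with primes denoting derivatives in $z$, then
\begin{equation}\label{radial}
\begin{split}
\PP U&=\partial_tU-\alpha(U''-U')+\beta U',\\
\MM U&=\partial_tU-\alpha(U''+U')+\beta U'-8\pi fU .
\end{split}
\end{equation}
Suppose that $|\phi|\le1$ and $z\ge2$. Then $\omega(z)=\frac12|v|(1+O(\eta))$. Also $\beta=S-8\pi g-8\pi\mu$. So \eqref{Abound}--\eqref{Sbound} give
\begin{equation}\label{coef}
|\omega(z)\alpha-1|+|\beta|\le C_0\big(\|g(t)\|_6+e^{-3z/4}\big).
\end{equation}

All the coefficients of $\MM$ and $\PP$, except that of $\nabla_x$, are bounded. The weak maximum principle therefore holds for bounded classical sub- and supersolutions, by the usual penalization with $\eps e^{Ct}\vv$. We apply it on slabs $\{t_0\le t\le t_1\}$, and on their intersections with $\{z\ge R\}$ or $\{R\le z\le R'\}$. The inequality must then be checked on $\{t=t_0\}$ and on the lateral boundaries $\{z=R\}$, $\{z=R'\}$.

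\subsection{Compactness}
We use the H\"older estimate of Golse, Imbert, Mouhot and Vasseur \cite[Theorem 3]{GIMV}. It concerns weak solutions of
\begin{equation}\label{kfp}
\partial_tw+v\cdot\nabla_xw=\nabla_v\cdot(A\nabla_vw)+B\cdot\nabla_vw+\Sigma
\end{equation}
in a kinetic cylinder, with $A$ bounded and uniformly elliptic and $B$ bounded. It bounds a H\"older norm of $w$, in a smaller cylinder with the same top centre, by $C(\|w\|_{L^2}+\|\Sigma\|_{L^\infty})$. The exponent and the constant depend only on the cylinders and on the bounds for $A$ and $B$.

Both $f$ and $g$ solve \eqref{kfp} with $A=A[f]$ and $B=\nabla_x\phi-b[f]$. The sources are respectively
\begin{equation}\label{sources}
\Sigma=8\pi f^2\qquad\text{and}\qquad\Sigma=8\pi fg+(c[g]-v\cdot\nabla_x\phi)\mu=O(\eta).
\end{equation}
For large $t$, the matrix $A[f]$ is uniformly elliptic on each bounded set of velocities. Indeed, for a unit vector $e$,
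\begin{equation}\label{Aee}
A[f]e\cdot e=\int\frac{|(v-v_*)\times e|^2}{|v-v_*|^3}\,f_*\,dv_*,
\end{equation}
and by \eqref{hyp} a fixed positive mass lies inside a fixed ball and outside a thin cylinder around the line $v+\R e$.

\begin{lem}\label{conv}
As $t\to\infty$, $\ \|g(t)\|_6\to0$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{conv}]
Let $t_n\to\infty$. By the H\"older estimate and \eqref{hyp}, a subsequence of $f(t_n+\cdot)$ converges in the norm $\|\cdot\|_6$, locally uniformly in time. The limit $f_\infty$ is a continuous distributional solution of \eqref{VPL}--\eqref{cons} for $t\in\R$, with positive density $\rho_\infty$ and potential $\phi_\infty$. We have to show that $f_\infty=\mu$.

The entropy is bounded, so $\DD(f)$ is integrable in $(t,x)$ by \eqref{Hthm}. Hence
$$(v-v_*)\times(\nabla_v-\nabla_{v_*})\sqrt{f_\infty f_{\infty*}}=0$$
in the sense of distributions. By continuity, $f_\infty f_{\infty*}$ is invariant under rotations of the pair $(v,v_*)$ about its midpoint. This is Boltzmann's functional equation, whose nonzero nonnegative solutions of finite mass and energy are Maxwellians (see e.g.\ \cite{Lions}). Thus
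$$\log f_\infty=a_0+a_1\cdot v+a_2|v|^2,$$
with coefficients continuous in $(t,x)$ and $a_2<0$. In particular $Q(f_\infty,f_\infty)=0$.

It follows that $(\partial_t+v\cdot\nabla_x)f_\infty=\nabla_x\phi_\infty\cdot(a_1+2a_2v)f_\infty$. The right-hand side is continuous, so $f_\infty$ is $C^1$ along free trajectories and we may divide by it. Identifying the powers of $v$, we get, in the sense of distributions,
$$\nabla_xa_2=0,\qquad\partial_ta_2\,I+\nabla_x^{\rm sym}a_1=0,\qquad\partial_ta_1+\nabla_xa_0=2a_2\nabla_x\phi_\infty .$$
Integration of the second equation over $\T$ shows that $a_2$ is constant. Then $\nabla_x^{\rm sym}a_1=0$, so $a_1$ does not depend on $x$. It vanishes because the total momentum does. Hence $\rho_\infty=C(t)e^{2a_2\phi_\infty}$, and
$$\int|\nabla_x\phi_\infty|^2dx=qC(t)\int\phi_\infty\big(e^{2a_2\phi_\infty}-1\big)dx\le0 .$$
So $\phi_\infty=0$, and \eqref{cons} gives $f_\infty=\mu$.
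\end{proof}

We need a linearized version of this rigidity. Let $\LL U:=\mu^{-1}\nabla_v\cdot(\mu A[\mu]\nabla_vU)+c[\mu U]$. It is classical \cite{DL,Guo02} that $\LL$ is symmetric in $L^2(\mu)$, that
$$-\int\LL U\,\overline U\mu\,dv=\DD_0(U):=\frac12\iint\frac{|(v-v_*)\times(\nabla U-(\nabla U)_*)|^2}{|v-v_*|^3}\,\mu\mu_*\,dvdv_*,$$
and that $\LL$ and $\DD_0$ vanish exactly on the collision invariants, that is on the span of $1,v,|v|^2$.

\begin{lem}\label{liouville}
Let $U$ be continuous on $(-\infty,0]\times\T\times\R^3$, with $|U|\le C\mu^{-1/4}$ and $\iint U\mu=0$. Assume that, in the sense of distributions,
\begin{equation}\label{lin}
\partial_tU+v\cdot\nabla_x(U+\Phi)=\LL U,\qquad-\Delta_x\Phi=q\int U\mu\,dv .
\end{equation}
Then $U=a_1\cdot v+a_2(|v|^2-3)$ for some constants $a_1\in\R^3$ and $a_2\in\R$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{liouville}]
Let $U_k(t,v)$ be a Fourier coefficient of $U$ in $x$, and $\rho_k:=\int U_k\mu\,dv$. Put $q_k:=q/|k|^2$ for $k\neq0$, and $q_0:=0$. Then
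\begin{equation}\label{link}
\partial_tU_k+ik\cdot v\,(U_k+q_k\rho_k)=\LL U_k .
\end{equation}
For $k=0$, the projection of $U_0$ on the collision invariants does not depend on time, and we subtract it. It remains to prove that $U_k=0$ for every $k$.

We view \eqref{link} as a parabolic equation for the operator $\mu^{-1}\nabla_v\cdot(\mu A[\mu]\nabla_v)$, with a source bounded by $C\vv\mu^{-1/4}$. Interior estimates bound $U_k$ in $W^{2,1}_{p,\rm loc}$ for all $p<\infty$, uniformly under translations of time. We multiply the equation by $\chi(v/L)^2\mu\overline{U_k}$, where $\chi$ is a cutoff function, and let $L\to\infty$. This shows first that $\mu A[\mu]\nabla U_k\cdot\nabla\overline{U_k}$ is integrable on bounded time intervals. Using $\partial_t\rho_k=-ik\cdot\int vU_k\mu\,dv$, it then gives
$$\frac{d\mathcal Y}{dt}=-2\DD_0(U_k),\qquad\mathcal Y:=\int|U_k|^2\mu\,dv+q_k|\rho_k|^2 .$$
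Since $\mathcal Y$ is bounded, $\DD_0(U_k)$ is integrable on $(-\infty,0)$.

Along some sequence $t_n\to-\infty$, the functions $U_k(t_n+\cdot)$ converge to a solution $V$ of \eqref{link}. The convergence is locally uniform, and it holds in $L^2(\mu)$ at each time by domination. By lower semicontinuity $\DD_0(V)=0$, so $V=a_0(t)+a_1(t)\cdot v+a_2(t)|v|^2$ and $\LL V=0$.

If $k=0$, then $V$ is also orthogonal to the collision invariants, so $V=0$. If $k\ne0$, the terms of degree $3$, $2$ and $1$ in \eqref{link} give successively $a_2=0$, $a_1=0$ and $(1+q_k)a_0=0$. In both cases $\mathcal Y(t_n)\to0$. As $\mathcal Y$ is nonnegative and nonincreasing, it vanishes identically.
\end{proof}

\begin{lem}\label{blowup}
Let $\ell\in\{9/2,6\}$, $t_n\to\infty$, $\eps_n>0$ and $G_n(s):=g(t_n+s)/\eps_n$. Assume that there is a constant $C$ such that, for every $L>0$,
$$|G_n|\le C\mu^{3/4}+o(1)\vv^{-\ell}\quad\text{uniformly on }[-L,0]\times\T\times\R^3,\quad\text{as }n\to\infty.$$
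Then, along a subsequence, $\|G_n(0)-G\|_\ell\to0$, where $G=(a_1\cdot v+a_2(|v|^2-3))\mu$ for some constants $a_1$, $a_2$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{blowup}]
We have $\eta(t_n+s)=O(\eps_n)$ for $s\in[-L,0]$. By \eqref{sources} and the H\"older estimate, a subsequence of $G_n$ converges locally uniformly on $(-\infty,0]\times\T\times\R^3$. The limit has the form $\mu U$ with $|U|\le C\mu^{-1/4}$. By the assumption, the convergence also holds in the norm $\|\cdot\|_\ell$, locally uniformly in $s$. In particular $\iint U\mu=0$.

The quadratic terms in the equation for $g$ are
$$\nabla_x\phi\cdot\nabla_vg+Q(g,g)=\nabla_v^2:(A[g]g)+\nabla_v\cdot\big((\nabla_x\phi-2b[g])g\big).$$
They are $O(\eta^2)$ as distributions, hence $o(\eps_n)$ by Lemma~\ref{conv}. So $U$ solves \eqref{lin}, and Lemma~\ref{liouville} applies.
\end{proof}

\section{Boundedness of $f/\mu$}\label{secbound}

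We first obtain a rate of convergence which is integrable in time.

\begin{lem}\label{poly}
We have $\|g(t)\|_6\le C(1+t)^{-10/9}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{poly}]
We claim that, for all small $\eps>0$ and all large $s$,
\begin{equation}\label{halving}
\sup_{t\ge s}\|g(t)\|_6\le\eps\quad\Longrightarrow\quad\sup_{t\ge s+\eps^{-9/10}}\|g(t)\|_6\le\eps/2 .
\end{equation}
The lemma follows from Lemma~\ref{conv} by iterating \eqref{halving} with $\eps=2^{-n}\eps_0$.

\step1 Assume the left-hand side of \eqref{halving}. Set $R':=\eps^{-11/20}$ and $\tilde g:=f-\mu e^{-\phi}$. By \eqref{Sbound} and \eqref{conj}, for $t\ge s$,
$$|\tilde g-g|+|\MM\tilde g|\le C\eps e^{-z}.$$
By \eqref{hyp} and \eqref{coef}, we can fix a large $R$ such that, for small $\eps$,
$$|\omega\alpha-1|+\omega|\beta|+8\pi z\omega f\le10^{-2}\qquad\text{on }\{t\ge s,\ R\le z\le R'\}.$$
On this set \eqref{radial} gives
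$$\MM e^{-3z/4}\ge\frac{e^{-3z/4}}{8\omega},\qquad\MM z^{-3}\ge\frac{z^{-4}}\omega\ge\eps^{33/40}z^{-3}.$$
Consequently, if $K$ is a large constant independent of $\eps$ and $s$, the function
$$\bar g:=K\eps e^{-3z/4}+K\big(\eps\exp(-\eps^{33/40}(t-s))+\eps^{11/10}\big)z^{-3}$$
satisfies $\MM\bar g\ge|\MM\tilde g|$. It dominates $|\tilde g|$ on $\{t=s\}$ and on $\{z=R\}$. It also does so for $z\ge R'$, where $|\tilde g|\le Cz^{-5}\le C\eps^{11/10}z^{-3}$. By comparison, $|\tilde g|\le\bar g$ for $z\ge R$. Hence, for $t\ge s$ and all $(x,v)$,
\begin{equation}\label{polybar}
|g|\le C\eps\mu^{3/4}+C\big(\eps\exp(-\eps^{33/40}(t-s))+\eps^{11/10}\big)\vv^{-6}.
\end{equation}

\step2 Suppose that the claim is false. There are then $\eps_n\to0$, $s_n\to\infty$ and $t_n\ge s_n+\eps_n^{-9/10}$ such that $\sup_{t\ge s_n}\|g(t)\|_6\le\eps_n$ and $\|g(t_n)\|_6>\eps_n/2$. Since $33/40<9/10$, estimate \eqref{polybar} allows us to apply Lemma~\ref{blowup} with $\ell=6$. By \eqref{consg}, the limit $G$ has zero momentum and zero energy. So $G=0$, which contradicts $\|G\|_6\ge1/2$.
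\end{proof}

From now on we fix $\delta(t):=C(1+t)^{-10/9}$, with $C$ so large that $C_0\|g(t)\|_6\le\delta(t)$ and $|S|\le\delta$. We set
$$h:=e^\phi f/\mu,\qquad u:=1-h .$$
By \eqref{conj}, $\PP h=Sh$.

\begin{lem}\label{maxw}
If $f_0/\mu$ is bounded, then $h$ is bounded on $[0,\infty)\times\T\times\R^3$. Under the assumption of Theorem~\ref{main}{\rm(ii)}, we also have $\sup_xh(t,x,v)\to0$ as $|v|\to\infty$, for each $t\ge0$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{maxw}]
By \eqref{conj}, $K\exp(\int_0^t\delta-z)$ is a supersolution for $\MM$. For $K$ large it dominates $f$ at time $0$, hence at all times. The first assertion follows because $\delta$ is integrable.

By \eqref{radial}, $\PP e^{-z}\ge-Ce^{-z}$. So there is $C'$ such that $e^{C't}(\eps+Ke^{-z})$ is a supersolution for $\PP-S$, for all $\eps,K>0$. Given $\eps$, it dominates $h$ at time $0$ if $K$ is large. This proves the second assertion.
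\end{proof}

In the next two sections $f_0/\mu$ is bounded. By Lemma~\ref{maxw} and \eqref{Sbound}, we then have $f\le C\mu$, and
\begin{equation}\label{ubounds}
|\PP u|+|u+g/\mu|\le C\eta,\qquad|u|\le C_R\,\eta\ \text{ on }\{z\le R\}.
\end{equation}

\section{The general case - the front}\label{secfront}

Fix $\eps\in(0,1/10)$. We define
\begin{gather*}
d(t):=2\int_t^\infty\delta,\qquad Z_\pm(t,z):=z\pm\big(2\eps-d(t)+e^{-z/2}\big),\\
P_s^\pm(t,z):=P\big(t-s\pm d(t),\,Z_\pm(t,z)\big).
\end{gather*}
Here $s$ is a real parameter. The function $P_s^+$ is used for $t\ge s$, and $P_s^-$ for $t\ge s+1$.

\begin{lem}\label{barrier}
There are $R$ and $T$, depending on $\eps$ but not on $s$, such that the following properties hold on $\{t\ge T,\ z\ge R\}$.

{\rm(a)} $\PP P_s^+\ge0$ and $\PP P_s^-\le0$.

{\rm(b)} $P_s^+\le e^{8\eps}p_{t-s}$ and $P_s^-\ge e^{-8\eps}p_{t-s}$.

{\rm(c)} $P_s^+\ge1-\eps$ if $s\le t\le s+1$.

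{\rm(d)} For fixed $s$, $\ P_s^\pm-p_t\to0$ uniformly as $t\to\infty$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{barrier}]
We choose $T$ so that $d\le\eps$, $|\phi|\le\eps$ and $\delta\le1/2$ for $t\ge T$. We take $R\ge3$ with $e^{-R/2}\le\eps$, and we increase it below when needed. Then
\begin{equation}\label{shifts}
\eps\le\pm(Z_\pm-z)\le3\eps,\qquad0\le\pm(Z_\pm-|v|^2/2)\le4\eps .
\end{equation}

By \eqref{radial} and \eqref{eqP}, $\PP P_s^\pm=I_\pm\,\partial_tP+J_\pm\,\partial_zP$, where the derivatives of $P$ are taken at the shifted point, $Z_\pm'=1\mp\frac12e^{-z/2}$, and
$$I_\pm=1\mp2\delta-\alpha\,\omega(Z_\pm)Z_\pm'^{\,2},\qquad\pm J_\pm=2\delta\pm\beta Z_\pm'+\frac\alpha4e^{-z/2}\big(1\mp e^{-z/2}\big).$$
By \eqref{coef}, $|\beta Z_\pm'|\le2\delta+2C_0e^{-3z/4}$, and $\alpha\ge1/(4\omega)$ for large $z$. Hence $\pm J_\pm\ge0$ if $R$ is large. By \eqref{coef} and \eqref{shifts},
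\begin{align*}
\alpha\,\omega(Z_+)Z_+'^{\,2}&\ge(1-\delta)\,\big(1-2C_0e^{-3z/4}\big)\big(1+\eps/z\big)^{1/2}\big(1-\tfrac12e^{-z/2}\big)^2,\\
\alpha\,\omega(Z_-)Z_-'^{\,2}&\le(1+\delta)\,\big(1+C_0e^{-3z/4}\big)\big(1-\eps/z\big)^{1/2}\big(1+\tfrac12e^{-z/2}\big)^2.
\end{align*}
For large $z$ the term $\eps/z$ dominates the exponentials. The first right-hand side is then at least $1-\delta$, and the second is at most $1+\delta$. So $\pm I_\pm\le0$. Since $\partial_tP\le0\le\partial_zP$, we have proved (a).

Property (b) follows from \eqref{shifts} and Lemma~\ref{basic}(a). For (c), note that $P_s^+\ge P(2,R)$, which tends to $1$ as $R\to\infty$. Property (d) follows from Lemma~\ref{basic}(c). Indeed, bounded shifts of $t$ and of $|v|^2/2$ change $|v|-(6t)^{1/3}$ by $o(1)$ where $|v|\ge t^{1/3}$, and elsewhere this quantity tends to $-\infty$.
\end{proof}

\begin{prop}\label{propfront}
Under the assumption of Theorem~\ref{main}{\rm(ii)}, $\ \sup_{x,v}|u(t)-p_t|\to0$ as $t\to\infty$. Consequently \eqref{front} holds.
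\end{prop}

\begin{proof}[Proof of Proposition~\ref{propfront}]
Let $\eps,R,T$ be as in Lemma~\ref{barrier}, and let $K:=\sup h$, so that $|\PP u|\le K\delta$. Choose $t_0\ge T$ such that $K\int_{t_0}^\infty\delta\le\eps$ and $|u|\le\eps$ on $\{t\ge t_0,\ z\le R\}$. By Lemma~\ref{maxw}, there is $R'\ge R$ such that
$$|u(t_0)-1|\le\eps+K\,\mathbf 1_{z\le R'}.$$
Choose $L\ge2$ with $P(L-1,R')\le\eps$. Then $P_{t_0-L}^-\le\eps$ on $\{t\ge t_0,\ R\le z\le R'\}$.

On $\{t\ge t_0,\ z\ge R\}$, the function $V:=P_{t_0}^+-P_{t_0-L}^-$ is a supersolution for $\PP$. It is nonnegative by the monotonicity of $P$. At time $t_0$ it is at least $1-2\eps\ge1/2$ for $z\le R'$. Put $Y:=2KV+2\eps+K\int_{t_0}^t\delta$, so that $\PP Y\ge|\PP u|$. The inequalities
$$P_{t_0-L}^--Y\le u\le P_{t_0}^++Y$$
hold on $\{t=t_0\}$ and on $\{z=R\}$. By comparison they hold on $\{t\ge t_0,\ z\ge R\}$.

By Lemma~\ref{barrier}(d), $V$ tends to $0$ uniformly, and $\limsup_{t\to\infty}\sup_{z\ge R}|u-p_t|\le3\eps$. On $\{z\le R\}$, both $u$ and $p_t$ tend to $0$ uniformly. As $\eps$ is arbitrary, the first assertion follows. Together with \eqref{ubounds} and Lemma~\ref{basic}(c), it gives \eqref{front}.
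\end{proof}

\section{The general case - decay estimates}\label{secdecay}

We introduce
$$N(t):=\max\Big(1,\ \sup_{0\le s\le t}\frac{\eta(s)}{E(s)}\Big),\qquad r(t):=\frac{g(t)}\mu+p_t .$$
The function $N$ is finite and nondecreasing. We do not yet know that it is bounded.

\begin{lem}\label{duhamel}
Let $\kappa:=1+\sup|u|$ or, under the assumption of Theorem~\ref{main}{\rm(ii)}, let $\kappa>0$ be arbitrary. There are an absolute constant $C_1$ and a constant $C_\kappa$ such that, for all large $t$ and all $(x,v)$,
\begin{equation}\label{key}
|r(t)|\le C_1\kappa\,p_{t-t^{1/4}}+C_\kappa N(t)\big(E(t)\vv^3+j_t\big).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{duhamel}]
We use Lemma~\ref{barrier} with $\eps:=\min(\kappa,1/20)$. Fix a large time $t_1$, and put $t_0:=t_1^{1/4}$ and $N:=N(t_1)$. All constants below are independent of $t_1$. If $t_1$ is large, then $t_0\ge T+1$ and
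\begin{equation}\label{start}
|u(t_0)-P_0^\pm(t_0)|\le\kappa\qquad\text{on }\{z\ge R\}.
\end{equation}
This is trivial for the first choice of $\kappa$. For the second, it follows from Proposition~\ref{propfront} and Lemma~\ref{barrier}(d).

On $\Omega:=\{t_0\le t\le t_1,\ z\ge R\}$ we define
$$W(t,z):=\int_{t_0-1}^tE(s)\,P_s^+(t,z)\,ds .$$
By Lemma~\ref{barrier}(a) and (c), and because $E$ is nonincreasing,
$$\PP W\ge E(t)P_t^+(t,z)\ge E(t)/2,\qquad W\ge\int_{t-1}^tE(s)P_s^+\,ds\ge E(t)/2 .$$
On the other hand, \eqref{ubounds} gives $|\PP u|\le CNE(t)$ on $\Omega$, and $|u|\le C_\kappa NE(t)$ on $\{z=R\}$. On that boundary, the monotonicity of $P$ also gives
$$P_0^-\le P(t-1,R)\le C_\kappa M(t-1)\le C_\kappa E(t).$$
With \eqref{start} and Lemma~\ref{barrier}(c), the comparison principle yields
$$P_0^--2\kappa P_{t_0}^+-C_\kappa NW\le u\le P_0^++2\kappa P_{t_0}^++C_\kappa NW\qquad\text{on }\Omega .$$

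We now take $t=t_1$ and use Lemma~\ref{barrier}(b), together with $\eps\le\kappa$ and $p_t\le p_{t-t_0}$. For $z\ge R$ we obtain
$$|u-p_t|\le C_1\kappa\,p_{t-t_0}+C_\kappa N\int_{t_0-1}^tE(s)\,p_{t-s}\,ds .$$
By Lemma~\ref{basic}(b) and Lemma~\ref{norms}(b), the integral is at most
$$j_t+E(t-t_0)\int_0^\infty p_s\,ds\le j_t+CE(t)\vv^3 .$$
For $z\le R$ we have directly $|u|+p_t\le C_\kappa NE(t)$. Finally $r=p_t-u+O(\eta)$ by \eqref{ubounds}, and \eqref{key} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} in {\bf Case 2}]
The bound $f\le C\mu$ and the limit \eqref{front} have already been proved. Let $\vartheta:=\lim_{t\to\infty}1/N(t)\in[0,1]$.

\step1 Suppose that $\vartheta=0$, or that the assumption of (ii) holds. We prove that
\begin{equation}\label{limit}
\Big\|\frac{g(t)}{N(t)E(t)}-\frac\vartheta6(|v|^2-3)\mu\Big\|_{9/2}\to0 .
\end{equation}
Let $t_n\to\infty$ and $\eps_n:=N(t_n)E(t_n)$. By \eqref{key} and the bounds of Lemma~\ref{norms} in the norm $\|\cdot\|_{(\infty)}$,
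$$|g(t)|\le\mu|r(t)|+\mu p_t\le N(t)E(t)\big(C\mu^{3/4}+o(1)\vv^{-9/2}\big).$$
For $s\in[-L,0]$ we have $N(t_n+s)\le N(t_n)$, and $E(t_n+s)/E(t_n)\to1$ uniformly. So Lemma~\ref{blowup} applies with $\ell=9/2$. Along a subsequence, $g(t_n)/\eps_n$ converges in the norm $\|\cdot\|_{9/2}$ to $G=(a_1\cdot v+a_2(|v|^2-3))\mu$.

This norm does not control the energy, so we identify $G$ through $r_n:=r(t_n)/\eps_n$. Since $\|p_t\|_{(\infty)}=o(E(t))$, we have $r_n\to G/\mu$ pointwise. By \eqref{key} and Lemma~\ref{norms},
$$|r_n-G/\mu|\le C_\kappa\vv^3+e_n,\qquad\text{with }e_n\ge0\text{ and }\limsup_{n\to\infty}\|e_n\|_{(1)}\le C_1\kappa\vartheta .$$
We apply dominated convergence to $\min(|r_n-G/\mu|,C_\kappa\vv^3)$ and get
$$\limsup_{n\to\infty}\|r_n-G/\mu\|_{(1)}\le C_1\kappa\vartheta .$$
Either $\vartheta=0$ or $\kappa$ is arbitrary, so the left-hand side vanishes. By \eqref{consg},
$$\iint v\,r(t)\mu=0,\qquad\iint|v|^2r(t)\mu=E(t)+O(\eta(t)^2),$$
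and $\eta(t_n)^2=o(\eps_n)$. Hence $G$ has zero momentum, and $\int|v|^2G\,dv=\vartheta$. This means that $a_1=0$ and $a_2=\vartheta/6$. The limit does not depend on the subsequence, which proves \eqref{limit}.

\step2 We show that $N$ is bounded. If it were not, we would have $\vartheta=0$, and there would be times $t_n\to\infty$ with $\eta(t_n)\ge\frac12N(t_n)E(t_n)$. This contradicts \eqref{limit}.

Therefore $\eta\le CE$. As $E\sim6\Theta$, this is the bound on $\|f(t)-\mu\|_{9/2}$ in (i). Under the assumption of (ii), we multiply \eqref{limit} by $N(t)\to1/\vartheta$ and obtain \eqref{lawf}.

\step3 We turn to the entropy. Since $N$ is bounded, \eqref{key} and Lemma~\ref{norms} give
\begin{equation}\label{L2}
\limsup_{t\to\infty}\frac{\|g(t)/\mu+p_t\|_{(2)}}{\|p_t\|_{(2)}}\le C_1\kappa .
\end{equation}
By Lemma~\ref{mass},
$$\|p_t\|_{(2)}^2=M(2t)\sim\frac{\sqrt{10}}\pi\exp\big(-(9t^2/5)^{1/3}\big).$$
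We write $H(f|\mu)=\iint\mathcal H(g/\mu)\,\mu$, where $\mathcal H(y):=(1+y)\log(1+y)-y\in[0,y^2]$. The entropy bound in (i) follows from \eqref{L2}.

Under the assumption of (ii), $\kappa$ is arbitrary, so $\|g/\mu\|_{(2)}^2\sim M(2t)$. On the set $\{|v|\le(5t)^{1/3}\}$, $g/\mu$ tends to $0$ uniformly by \eqref{front}, and thus $\mathcal H(g/\mu)=(\frac12+o(1))(g/\mu)^2$. Outside this set $g/\mu$ is bounded, and the mass of $\mu$ is
$$O\big(t^{1/3}\exp(-(25t^2/8)^{1/3})\big)=o(M(2t)),$$
because $25/8>9/5$. Hence $H(f(t)|\mu)\sim\frac12M(2t)$, which is \eqref{lawH}.
\end{proof}

\begin{rem}\label{remlimit}
Suppose that $\phi=0$ and that $f_0/\mu$ tends to a constant $h_\infty\ne1$ as $|v|\to\infty$, uniformly in $x$. Then $|S|\le C/\vv$ by \eqref{Abound}, so $|\PP h|\le\eps+C_\eps e^{-z}$ for every $\eps>0$. The second barrier of Lemma~\ref{maxw} shows that $h(t)\to h_\infty$ as $|v|\to\infty$, for each $t$. The arguments of Sections~\ref{secfront} and~\ref{secdecay} then apply with $u$ and $g$ divided by $1-h_\infty$. The profile in \eqref{lawf} is multiplied by $1-h_\infty$, and the right-hand side of \eqref{lawH} by $(1-h_\infty)^2$.
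\end{rem}

\section{The {\bf Case 1} of spatially homogeneous data}\label{sechom}

Here $\rho=1$ and $\phi=0$. To complete the proof of Theorem~\ref{main}, we only have to check that $\sup_t\|f(t)\|_{10}<\infty$. Uniform pointwise bounds of this kind also appear in \cite{FW}. We give a short derivation from the following three results, in which $L^2_k$ denotes the space with norm $\|\vv^kf\|_{L^2}$.

\begin{itemize}
\item[(A)] Guillen and Silvestre \cite[Theorems 1.2, 2.1 and 2.3]{GS}: a continuous datum $0\le f_0\le C\mu$ has a unique global classical solution. It is continuous up to $t=0$ and bounded by a Gaussian on each bounded time interval. For $t>0$ it is positive and in the Schwartz class, and its Fisher information $\int|\nabla f|^2/f$ is finite and nonincreasing.
\item[(B)] Carrapatoso, Desvillettes and He \cite[Theorem 2 and Lemma 8]{CDH}: if $f_0$ has finite entropy and moments of all orders, then $H(f(t)|\mu)=O(t^{-n})$ for every $n$, and each moment of $f(t)$ grows at most linearly.
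\item[(C)] Silvestre \cite{Sil}, in the form of \cite[Theorem 2.2]{GS}: for $k$ large, a bound on $\sup_{[t-1,t]}\|f\|_{L^2_k}$ for a normalized classical solution implies a bound on $\|f(t)\|_{L^\infty}$.
\end{itemize}

\step1 By (A) and the Sobolev inequality, $f(t)$ is bounded in $L^3$ for $t\ge1$. By (B), the Csisz\'ar--Kullback--Pinsker inequality and interpolation, $\int\vv^k|g(t)|\,dv\to0$ for every $k$. A second interpolation gives $\|g(t)\|_{L^2_k}\to0$ for every $k$. By (C), $f$ is uniformly bounded for $t\ge2$.

\step2 By \eqref{Amu}, the eigenvalues of $A[\mu](v)$ are comparable to $\vv^{-3}$ in the direction of $v$, and to $\vv^{-1}$ in the orthogonal directions. So $A[\mu]e\cdot e$ is comparable to
$$\mathfrak a_v(e):=\vv^{-3}\big(|e|^2+|v\times e|^2\big).$$
We use formula \eqref{Aee} for $g$, separate the regions $|v_*|\le|v|/2$ and $|v_*|>|v|/2$, and apply the Cauchy--Schwarz inequality. This gives $|A[g]e\cdot e|\le C\|g\|_{L^2_4}\,\mathfrak a_v(e)$ for $|v|\ge1$, and the same bound is immediate for $|v|\le1$. The forms $\mathfrak a_v$ and $\mathfrak a_{v_0}$ are comparable when $|v-v_0|$ is bounded. Hence, for large $t$, $A[f](t,v)$ is comparable to $A[\mu](v_0)$ on the ellipsoid $v_0+A[\mu](v_0)^{1/2}B_1$, uniformly in $v_0$.

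\step3 In the variable $y$ defined by $v=v_0+A[\mu](v_0)^{1/2}y$, the equation $\partial_tf=A[f]:\nabla_v^2f+(8\pi f)f$ is thus uniformly parabolic on $(t-1,t]\times B_1$, with a bounded coefficient of order zero. The local maximum principle \cite[Chapter VII]{Lieb} bounds $f$ at the top centre of this cylinder by a constant times its $L^2$ norm on the cylinder. The Jacobian of the change of variable is comparable to $\langle v_0\rangle^{-5/2}$. For large $t$ we conclude that
$$f(t,v_0)\le C\langle v_0\rangle^{5/4}\sup_{t-1\le s\le t}\|f(s)\|_{L^2(B(v_0,C))}\le C\langle v_0\rangle^{-10},$$
by Step 1. Bounded times are covered by (A). So \eqref{hyp} holds, and Theorem~\ref{main} is proved in {\bf Case 1}. \qed

\end{document}
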